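\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\title[Unitary representations of $\mathrm{Aut}(\mathbb{C})$]{Unitary representations of $\mathrm{Aut}(\mathbb{C})$ and of its model theoretic relatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \textit{Mathematics Subject Classification}. Primary 22A25; Secondary 03C45, 12F20, 22D55.}
\thanks{\textit{Key words and phrases}. Automorphism groups, unitary representations, property (T), supersimple theories.}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\SU}{SU}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
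\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\begin{abstract}
We classify the continuous unitary representations of the automorphism group of the complex field. Each of them is, in a unique way, a direct sum of representations induced from the locally compact groups $\aut(\QQ(t_1,\ldots,t_n)^{\alg})$, $n\geqslant 0$. The analogous statement holds for every sufficiently saturated and homogeneous structure of finite SU-rank. We assume neither $\aleph_0$-categoricity, nor absence of algebraicity, nor any finiteness property of the representation.

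We also prove that $\aut(\CC)$ has Kazhdan's property (T), and that so does the automorphism group of every countable saturated $\omega$-stable structure.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
In 1939 Eugene Wigner wanted a list of all possible elementary particles, which for him meant a list of irreducible unitary representations of the Poincar\'e group \cite{wigner}. His answer had two parts. A particle has a momentum, and everything else about it is recorded by a representation of the stabilizer of this momentum, the ``little group''. The automorphism group of the field $\CC$ is as far from physics as a group can be, since only two of its elements are continuous. Nevertheless, we will see that it follows Wigner's pattern. The role of a momentum is played by an algebraically closed subfield of finite transcendence degree, and the little group is the automorphism group of that subfield.

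Let $M$ be a structure, and give $\aut(M)$ the topology of pointwise convergence on the discrete set $M$. The unitary representations of $\aut(M)$ were described by Lieberman \cite{lieberman} for a pure set, and by Tsankov \cite{tsankov} for every $\aleph_0$-categorical $M$. Evans and Tsankov \cite{evtsa} deduced that these groups have property (T), and Ibarluc\'ia \cite{ibarlucia} extended property (T) to all Roelcke precompact Polish groups. Tsankov's classification rests on the fact that every open subgroup has only finitely many double cosets. This fails for the classical structures of algebra, and one is led to the following.

\begin{problem}\label{problem}
Describe the unitary representations of $\aut(M)$, and decide whether $\aut(M)$ has property (T), when $M$ is saturated but not $\aleph_0$-categorical. In particular, do this for the field $\CC$.
\end{problem}

We know of two lines of work which go beyond $\aleph_0$-categoricity. Chevalier and Hrushovski \cite{chehru} asked for a structure theorem under more general hypotheses. They obtained one for Hilbert spaces which are interpretable in the theory and satisfy a finiteness condition called \emph{scatteredness}. These are hypotheses on the representation, so their theorem does not by itself describe all representations of a given group. Barritault, Jahel and Joseph \cite{bjj} classify the representations of \emph{dissociated} permutation groups, prove property (T) for them, and give examples which are not Roelcke precompact. Their condition concerns intersections of finite sets and excludes algebraicity. It fails in $\CC$, where $t$ and $t+1$ have the same stabilizer.

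The automorphism groups of algebraically closed fields have also been studied for their own sake. Lascar \cite{lascar} proved that $\aut(\CC/\QQ^{\alg})$ is simple. Rovinsky investigated their open subgroups and their smooth and admissible representations, in connection with motives (see the survey \cite{rovinsky}).

In this paper we solve Problem \ref{problem} for $\CC$. The classification is proved for all supersimple theories of finite rank, and the theorem behind property (T) is proved with no bound on the rank. In infinite rank the classification is false in the form given here (Example \ref{forest}), and we do not offer a replacement.

\subsection{Summary of results}
Let $M$ be a model of a supersimple theory, saturated and homogeneous enough (Definition \ref{rich}), and let $G=\aut(M)$. Let $\A$ be the family of algebraic closures of finite tuples in $M^{\eq}$. For $A\in\A$ and a unitary representation of $G$, let $P_A$ be the orthogonal projection onto the space of vectors fixed by the pointwise stabilizer of $A$.

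It is not surprising that $P_A$ and $P_B$ commute when $A$ and $B$ are independent over $A\cap B$. The difficulty is that in a field, as in any theory which is not one-based, two algebraically closed sets may be dependent over their intersection. Theorem \ref{commute} says that, in finite rank, unitary representations do not see such dependence:
$$P_AP_B=P_{A\cap B}\qquad\text{for all }A,B\in\A .$$
The main result, Theorem \ref{classification}, follows. Every unitary representation of $G$ is uniquely a sum of representations induced from the groups $\gal(A)$ of elementary permutations of the sets $A\in\A$. For the complex field this gives a bijection of unitary duals (Corollary \ref{complex})
$$\widehat{\aut(\CC)}\;=\;\bigsqcup_{n\geqslant 0}\widehat{\Gamma_n},\qquad \Gamma_n=\aut\big(\QQ(t_1,\ldots,t_n)^{\alg}\big).$$

The second result is Theorem \ref{kazhdan}. It gives a Kazhdan set with two elements, with constant $\sqrt{2-\sqrt3}$, in the group $\aut(M/\acl^{\eq}(\emptyset))$. Property (T) for $\aut(\CC)$ and for countable saturated $\omega$-stable structures is Corollary \ref{propertyT}. The results depend on each other as follows.
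$$\xymatrixcolsep{2.6pc}\xymatrix{
\txt{independence gives\\orthogonality\\(Proposition \ref{orthogonal})}\ar@{=>}[r]^-{\txt{\scriptsize finite\\\scriptsize rank}}\ar@{=>}[d]^-{\text{ Lemma \ref{free.action}}} &
\txt{$P_AP_B=P_{A\cap B}$\\(Theorem \ref{commute})}\ar@{=>}[r] &
\txt{classification\\(Theorem \ref{classification})}\\
\txt{finite Kazhdan set\\(Theorem \ref{kazhdan})}\ar@{=>}[r] &
\txt{property (T)\\(Corollary \ref{propertyT})}}$$

\subsection{Credits}
Several ingredients have earlier sources. The constancy of inner products on independent pairs is an argument of Hrushovski \cite{approx}. Versions of Proposition \ref{orthogonal} for definable inner products appear in \cite{ibarlucia} and \cite{chehru}. Alternating products of projections are used in \cite{chehru} to obtain commutation from scatteredness.

The rank argument in Lemma \ref{zigzag} is a form of the one used to eliminate imaginaries in \cite[1.10]{acfa}, \cite[2.9]{chapil} and \cite[Section 4.3]{hoffmann}. The counterpart of Theorem \ref{commute} for actions on sets is the weak elimination of ultraimaginaries in finite rank \cite{plusultra}. Our contribution at this point is to turn that argument into an identity between operators which is valid in every representation.

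Proving property (T) by means of a suitable action of a free group is the method of \cite{evtsa} and \cite{ibarlucia}. In stable theories, a group action is extended along independent copies indexed by the group in \cite[Section 3.5]{hoffmann}. Lemma \ref{free.action} is a version of that construction for free groups which does not need stationarity.

\section{Prelude}

\subsection{Preliminaries and conventions}
Throughout, $T$ is a complete \textbf{supersimple} theory with infinite models, and $\mathfrak{C}$ is its monster model. Elements and sets are taken from $\mathfrak{C}^{\eq}$, and $\acl$ is computed there. A set $X$ is \emph{closed} if $X=\acl(X)$. We put $X\vee Y:=\acl(X\cup Y)$ and $O:=\acl(\emptyset)$. We say that $T$ has \emph{finite rank} if $\SU(a)<\omega$ for every finite tuple $a$.

Forking independence is denoted by $\ind$. We use its invariance, symmetry, transitivity and extension without comment. We also need the properties below, for which see \cite{kimpil} and \cite{wagner}. The last two rely on the elimination of hyperimaginaries in supersimple theories \cite{bpw}.

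\begin{fact}\label{forking}
\begin{enumerate}
\item If $X\ind_Z Y$, then $X\vee Z\ind_Z Y\vee Z$ and $(X\vee Z)\cap(Y\vee Z)=\acl(Z)$.
\item For every finite tuple $a$ and every set $Z$, there is a finite $Z_0\subseteq Z$ such that $a\ind_{Z_0}Z$.
\item If $a$ is a finite tuple and $Z\subseteq Y$, then $\SU(a/Y)\leqslant\SU(a/Z)$, with equality if and only if $a\ind_Z Y$.
\item Let $Z$ be closed, $Z\subseteq X\cap Y$ and $X\ind_Z Y$. Let $p$ over $X$ and $q$ over $Y$ be non-forking extensions of the same complete type over $Z$, possibly in infinitely many variables. Then $p\cup q$ has a realization which is independent from $X\cup Y$ over $Z$.
\item If $X,Y\subseteq W$ are closed sets, $a\ind_X W$ and $a\ind_Y W$, then $a\ind_{X\cap Y}W$.
\end{enumerate}
\end{fact}

We fix a model $M\prec\mathfrak{C}$ and put
$$G:=\aut(M),\qquad \A:=\{\acl(a)\;|\;a\text{ is a finite tuple from }M^{\eq}\}.$$
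The group $G$ acts on $M^{\eq}$ and on $\A$. The pointwise stabilizer of $X\subseteq M^{\eq}$ is denoted by $G_X$. The groups $G_a$, for finite $a$, form a basis of neighbourhoods of the identity.

\begin{lemma}\label{lattice}
Every closed subset of a member of $\A$ belongs to $\A$. If $T$ has finite rank, then $(\A,\subsetneq)$ is well-founded.
\end{lemma}

\begin{proof}
Let $C'\subseteq C\subseteq\acl(a)$ be closed. If $a\ind_{C'}C$, then $C=C'$ by Fact \ref{forking}(1). Together with Fact \ref{forking}(2) this gives the first statement. Together with Fact \ref{forking}(3) it shows that $C'\subsetneq C$ implies $\SU(a/C)<\SU(a/C')\leqslant\SU(a)$, which gives the second.
\end{proof}

\begin{definition}\label{rich}
We call $M$ \emph{rich} if
\begin{enumerate}
\item[(R1)] every type in finitely many variables over a member of $\A$ is realized in $M^{\eq}$, and
\item[(R2)] every elementary bijection between two members of $\A$ extends to an element of $G$.
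\end{enumerate}
\end{definition}

\begin{example}[Saturated models]\label{saturated}
Members of $\A$ have cardinality at most $|T|$. Hence every $|T|^+$-saturated, strongly $|T|^+$-homogeneous model is rich.

The countable saturated model of an $\omega$-stable theory is rich too. Indeed, let $p$ be a complete type over $A=\acl(a)$. By $\omega$-stability, $p$ is the unique non-forking extension of its restriction to some finite $a'\subseteq A$ containing $a$. Every extension of $p|_{a'}$ to $A=\acl(a')$ is non-forking, so $p|_{a'}$ implies $p$. This gives (R1), and (R2) follows from (R1) by back-and-forth.
\end{example}

\begin{example}[Fields]\label{fields}
An algebraically closed field of infinite transcendence degree is a saturated model of a strongly minimal theory, so it is rich and has finite rank. By elimination of imaginaries, the members of $\A$ correspond to the algebraically closed subfields of finite transcendence degree. Two of them lie in the same $G$-orbit exactly when their transcendence degrees are equal.

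Other theories of finite rank are those of groups of finite Morley rank and, among unstable theories, those of pseudofinite fields.
\end{example}

From now on \textbf{we assume that $M$ is rich}.

\begin{lemma}\label{moving}
\begin{enumerate}
\item Let $D\in\A$, and let $\bar c$ enumerate the algebraic closure of a finite tuple from $\mathfrak{C}^{\eq}$. Then $\tp(\bar c/D)$ is realized in $M^{\eq}$.
\item Every elementary map $X\to M^{\eq}$ with $\acl(X)\in\A$ extends to an element of $G$.
\item For all $A,B,C\in\A$ there is $g\in G_C$ such that $gA\ind_C B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\bar c$ enumerate $\acl(c)$, with $c$ finite. By (R1), some automorphism of $\mathfrak{C}$ over $D$ moves $c$ into $M^{\eq}$. It moves all of $\bar c$ into $M^{\eq}$.

(2) The map extends to an elementary bijection from $\acl(X)$ onto a member of $\A$, and (R2) applies.

(3) Let $\bar a$ enumerate $A$. By (1), a non-forking extension of $\tp(\bar a/C)$ to $B\vee C$ has a realization $\bar a'$ in $M^{\eq}$. Apply (2) to the map which fixes $C$ and sends $\bar a$ to $\bar a'$.
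\end{proof}

\begin{remark}\label{naming}
If we name the elements of $O$ by constants, then $\A$, $\ind$ and the ranks do not change, $M$ remains rich, and $G$ is replaced by $G_O$. Hence the results of Sections \ref{sec:galois} and \ref{sec:finite} apply to $G_O$ as well.
\end{remark}

\subsection{Representations}
A \emph{representation} is a strongly continuous unitary representation on a complex Hilbert space, which need not be separable. We use the same letter for an element of the group and for the corresponding operator.

Let $\Gamma$ be a topological group, $Q\subseteq\Gamma$ and $\varepsilon>0$. Then $(Q,\varepsilon)$ is a \emph{Kazhdan pair} if every representation of $\Gamma$ which has a unit vector $v$ with $\sup_{g\in Q}\|gv-v\|<\varepsilon$ has a non-zero invariant vector. The group has \emph{property (T)} if it has a Kazhdan pair with $Q$ compact.

\begin{fact}[Alaoglu--Birkhoff \cite{alabir}]\label{convex}
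Let $\Gamma$ be a group of unitary operators and let $v$ be a vector. The orthogonal projection of $v$ onto the space of $\Gamma$-invariant vectors lies in the closed convex hull of $\Gamma v$.
\end{fact}

\begin{fact}[Kesten \cite{kesten}]\label{kesten}
In the regular representation of the free group on $s$ and $t$, the operator $s+s^{-1}+t+t^{-1}$ has norm $2\sqrt3$.
\end{fact}

\section{Galois theory for representations}\label{sec:galois}

\subsection{Galois groups of closed sets}
Let $A=\acl(a)\in\A$. Its setwise stabilizer $N_A\leqslant G$ contains $G_a$, so it is open.

\begin{definition}
We put $\gal(A):=N_A/G_A$ and give it the quotient topology. By (R2), this is the group of all elementary permutations of $A$.
\end{definition}

\begin{lemma}\label{loc.compact}
If $T$ is $\omega$-stable, then the topology of $\gal(A)$ is that of pointwise convergence on $A$. In particular, $\gal(A)$ is locally compact and $\gal(O)$ is compact.
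\end{lemma}

\begin{proof}
The restriction map from $N_A$ is continuous for the topology of pointwise convergence, and we check that it is open. Let $b$ be a finite tuple from $M^{\eq}$. Choose a finite $a'\subseteq A$ such that $\tp(b/A)$ is the unique non-forking extension of $\tp(b/a')$. If $\gamma\in\gal(A)$ fixes $a'$, then it fixes $\tp(b/A)$. So $\gamma\cup\id_b$ is elementary, and by Lemma \ref{moving}(2) it extends to an element of $N_A\cap G_b$.

For the last statement, the stabilizer of $a$ in $\gal(A)$ is open, and it is profinite because $A=\acl(a)$.
\end{proof}

\subsection{Invariant vectors and induced representations}
Let $H$ be a representation of $G$. For $A\in\A$, let $H_A$ be the space of $G_A$-invariant vectors and let $P_A$ be the orthogonal projection onto $H_A$. We have
$$gP_A=P_{gA}\,g\quad\text{for }g\in G,\qquad\qquad P_AP_C=P_CP_A=P_C\quad\text{for }C\subseteq A .$$

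\begin{lemma}\label{dense}
The union of the spaces $H_A$, for $A\in\A$, is dense in $H$.
\end{lemma}

\begin{proof}
Let $v\in H$ and $\varepsilon>0$. By continuity there is a finite tuple $a$ such that $\|gv-v\|\leqslant\varepsilon$ for all $g\in G_a$. Put $A=\acl(a)$. By Fact \ref{convex}, $\|P_Av-v\|\leqslant\varepsilon$.
\end{proof}

\begin{definition}
The \emph{new part} of $H$ at $A\in\A$ is
$$H^A:=\{v\in H_A\;|\;P_Cv=0\text{ for every }C\in\A\text{ with }C\subsetneq A\}.$$
\end{definition}

Since $gH^A=H^{gA}$, the space $H^A$ is a representation of $\gal(A)$.

In the other direction, let $V$ be a representation of $\gal(A)$. We regard it as a representation of the open subgroup $N_A$, and denote by $I(A,V)$ the induced representation of $G$. It is characterized by an orthogonal decomposition
$$I(A,V)=\bigoplus_{B\in G\cdot A}V_B,\qquad gV_B=V_{gB},$$
in which $V_A=V$ as a representation of $N_A$. It is continuous because $N_A$ is open. The group $G_B$ acts trivially on $V_B$.

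\begin{lemma}\label{induced}
Let $H=I(A,V)$ and $D\in\A$. Then $H_D$ is the sum of those $V_B$ for which $B\subseteq D$. Consequently $H^D=V_D$ if $D\in G\cdot A$, and $H^D=0$ otherwise.
\end{lemma}

\begin{proof}
If $B\subseteq D$, then $G_D\subseteq G_B$ acts trivially on $V_B$. Suppose that $B\not\subseteq D$. By Lemma \ref{moving}(3), there are $g_0,g_1,\ldots\in G_D$ such that the sets $g_iB$ are independent over $D$. None of them is contained in $D$, so by Fact \ref{forking}(1) they are distinct. The components of a $G_D$-invariant vector in the spaces $V_{g_iB}$ all have the same norm as its component in $V_B$, so that component is zero.

This proves the first statement. It follows that the spaces $H_C$, for $C\subsetneq D$, span the sum of those $V_B$ for which $B\subsetneq D$. This gives the second statement.
\end{proof}

\subsection{Independence versus orthogonality}
The inner products in $H$ need not be definable in $M$. They are invariant, however, and this is enough.

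\begin{lemma}\label{constant}
Let $A,B,C\in\A$ with $C\subseteq A\cap B$, and let $v\in H_A$ and $w\in H_B$. If $g_1,g_2\in G_C$ satisfy $g_1A\ind_C B$ and $g_2A\ind_C B$, then
$$\langle g_1v,w\rangle=\langle g_2v,w\rangle .$$
\end{lemma}

\begin{proof}
Let $\bar a$ and $\bar b$ enumerate $A$ and $B$. For $g,h\in G$, the number $\langle gv,hw\rangle$ depends only on $\tp(g\bar a,h\bar b)$. Indeed, if $(g'\bar a,h'\bar b)$ has the same type, then Lemma \ref{moving}(2) gives $k\in G$ with $kg\bar a=g'\bar a$ and $kh\bar b=h'\bar b$. Then $kgv=g'v$ and $khw=h'w$.

Put $q_l(x,y):=\tp(g_l\bar a,\bar b/C)$ for $l=1,2$. We construct a sequence $\bar a_0,\bar b_0,\bar a_1,\bar b_1,\ldots$ in $M^{\eq}$, independent over $C$, such that $\bar a_0=\bar a$ and
$$(\bar a_i,\bar b_j)\models q_1\ \text{ for }i\leqslant j,\qquad (\bar a_i,\bar b_j)\models q_2\ \text{ for }i>j .$$
Suppose that the next term to be chosen is $\bar b_j$. The types $q_1(\bar a_i,y)$, for $i\leqslant j$, are non-forking extensions of $\tp(\bar b/C)$, and their domains are independent over $C$. By repeated use of Fact \ref{forking}(4), they have a common realization which is independent from $\bar a_0\ldots\bar a_j$ over $C$. By extension we may take it independent over $C$ from all the previous terms, and by Lemma \ref{moving}(1) we may take it in $M^{\eq}$. The term $\bar a_i$ is chosen in the same way, using the types $q_2(x,\bar b_j)$ for $j<i$.

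By Lemma \ref{moving}(2), there are $k_i,h_j\in G$ with $\bar a_i=k_i\bar a$ and $\bar b_j=h_j\bar b$. By the first paragraph,
$$\langle k_iv,h_jw\rangle=\begin{cases}\langle g_1v,w\rangle&\text{if }i\leqslant j,\\ \langle g_2v,w\rangle&\text{if }i>j.\end{cases}$$
After passing to a subsequence, $k_iv$ and $h_jw$ converge weakly, say to $v'$ and $w'$. Both iterated limits of $\langle k_iv,h_jw\rangle$ are then equal to $\langle v',w'\rangle$, so the two values coincide.
\end{proof}

\begin{prop}\label{orthogonal}
If $A,B,C\in\A$, $C\subseteq A\cap B$ and $A\ind_C B$, then $P_AP_B=P_BP_A=P_C$.
\end{prop}

\begin{proof}
Let $v\in H_A$, $w\in H_B$ and $\varepsilon>0$. By Fact \ref{convex}, there is a convex combination $u=\sum_{i=1}^n\lambda_ig_iv$, with $g_i\in G_C$, such that $\|u-P_Cv\|\leqslant\varepsilon$. By Lemma \ref{moving}(3), there is $h\in G_C$ such that
$$h(g_1A\vee\ldots\vee g_nA)\ind_C B .$$
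Lemma \ref{constant} gives $\langle hg_iv,w\rangle=\langle v,w\rangle$ for every $i$, so $\langle hu,w\rangle=\langle v,w\rangle$. Since $h$ fixes $P_Cv$, we get
$$|\langle v-P_Cv,w\rangle|=|\langle h(u-P_Cv),w\rangle|\leqslant\varepsilon\|w\| .$$
As $\varepsilon$ was arbitrary, $P_Bv=P_BP_Cv=P_Cv$. Thus $P_BP_A=P_C$, and the other equality follows by taking adjoints.
\end{proof}

For any closed $X\subseteq M^{\eq}$, let $H_X$ be the closure of the directed union of the spaces $H_A$ with $A\in\A$ and $A\subseteq X$. Let $P_X$ be the projection onto $H_X$. For $X\in\A$ this agrees with the previous notation.

\begin{cor}\label{orthogonal2}
If $X,Y,Z\subseteq M^{\eq}$ are closed, $Z\subseteq X\cap Y$ and $X\ind_Z Y$, then $P_YP_X=P_Z$.
\end{cor}

\begin{proof}
Let $v\in H_A$ and $w\in H_B$, where $A\subseteq X$ and $B\subseteq Y$ belong to $\A$. By Fact \ref{forking}(2), there is $C_0\in\A$ with $C_0\subseteq Z$ and $A\ind_{C_0}Z$. Then $A\ind_{C_0}Y$ by transitivity. For every $C\in\A$ with $C_0\subseteq C\subseteq Z$ we therefore have $A\vee C\ind_C B\vee C$, and Proposition \ref{orthogonal} gives $\langle v,w\rangle=\langle P_Cv,w\rangle$. As $C$ increases, $P_Cv$ tends to $P_Zv$. So $\langle v,w\rangle=\langle P_Zv,w\rangle$, and by density this holds for all $v\in H_X$ and $w\in H_Y$.
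\end{proof}

\section{If the rank is finite}\label{sec:finite}

\subsection{Zigzags}
Fix $A,B\in\A$ and put $C:=A\cap B$. By Lemma \ref{lattice}, $C\in\A$. Let $X_n:=A$ for even $n$ and $X_n:=B$ for odd $n$.

We define sets $A_n\in\A$ and elements $g_n\in G$, starting from $A_0:=A$, $A_1:=B$ and $g_0:=\id$. For $n\geqslant1$, put $D_n:=A_0\vee\ldots\vee A_n$. By Lemma \ref{moving}(3) there is $h_n\in G_{A_n}$ such that the set $A_{n+1}:=h_nA_{n-1}$ satisfies
\begin{equation}\label{markov}
A_{n+1}\ind_{A_n}D_n .
\end{equation}
Put $g_n:=h_ng_{n-1}$. An immediate induction shows that for all $n\geqslant 0$
\begin{equation}\label{pairs}
g_n\in G_C,\qquad A_n=g_nX_n,\qquad A_{n+1}=g_nX_{n+1},\qquad A_n\cap A_{n+1}=C .
\end{equation}
We call the sequence $(A_n)_{n<\omega}$ a \emph{zigzag}. The reader may think of a point in the plane, a line through it, a generic point on that line, a generic line through the new point, and so on.

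\begin{lemma}\label{zigzag}
Let $A=\acl(a)$ and assume that $r:=\SU(a/C)$ is finite. Then $A\ind_C A_n$ for every $n>r$.
\end{lemma}

\begin{proof}
For $n\geqslant1$, put $r_n:=\SU(a/A_n)$ and $W_n:=A_n\vee A_{n+1}$. By (\ref{markov}) we have $a\ind_{A_n}W_n$, so
$$r_n=\SU(a/W_n)\leqslant r_{n+1}\leqslant r .$$
Suppose that $r_n=r_{n+1}$. Then also $a\ind_{A_{n+1}}W_n$. Since $A_n\cap A_{n+1}=C$, Fact \ref{forking}(5) gives $a\ind_C W_n$, and so $r_n=r$. Hence the sequence $r_1,r_2,\ldots$ increases strictly until it reaches $r$. For $n>r$ we get $r_n=r$, which means that $A\ind_C A_n$.
\end{proof}

The next lemma says that walking along the zigzag has the same effect as projecting alternately onto $H_A$ and $H_B$. It needs no assumption on the rank.

\begin{lemma}\label{alternating}
Let $H$ be a representation of $G$ and put $E_n:=P_{X_n}$. For every $n\geqslant0$,
$$P_A\,g_n\,E_{n+1}=E_0E_1\cdots E_{n+1}.$$
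\end{lemma}

\begin{proof}
The case $n=0$ is trivial, so let $n\geqslant1$. By (\ref{markov}) and Proposition \ref{orthogonal},
$$P_{D_n}P_{A_n\vee A_{n+1}}=P_{A_n}.$$
We multiply by $P_A$ on the left and by $P_{A_{n+1}}$ on the right. Since $A\subseteq D_n$, this gives $P_AP_{A_{n+1}}=P_AP_{A_n}P_{A_{n+1}}$. Now (\ref{pairs}) yields
$$P_A\,g_nE_{n+1}=P_AP_{A_{n+1}}g_n=P_AP_{A_n}P_{A_{n+1}}g_n=P_A\,g_nE_nE_{n+1}.$$
The operator $g_{n-1}E_n=P_{A_n}g_{n-1}$ takes values in $H_{A_n}$, where $h_n$ acts trivially. Hence $g_nE_n=g_{n-1}E_n$, and
$$P_A\,g_nE_{n+1}=(P_A\,g_{n-1}E_n)\,E_{n+1}.$$
We conclude by induction.
\end{proof}

\begin{theorem}\label{commute}
Let $A=\acl(a)$ and $B$ belong to $\A$, and assume that $\SU(a/A\cap B)$ is finite. Then in every representation of $G$ we have
$$P_AP_B=P_BP_A=P_{A\cap B}.$$
\end{theorem}

\begin{proof}
We keep the notation above. Choose $m\geqslant 1$ with $2m>\SU(a/C)$. By Lemma \ref{zigzag} and Proposition \ref{orthogonal}, $P_AP_{A_{2m}}=P_C$. Lemma \ref{alternating} for $n=2m-1$ gives
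$$(P_AP_BP_A)^m=E_0\cdots E_{2m}=P_AP_{A_{2m}}\,g_{2m-1}=P_C\,g_{2m-1}=P_C ,$$
where the last equality holds because $g_{2m-1}\in G_C$.

Put $R:=P_BP_A-P_C$. Since $H_C\subseteq H_A\cap H_B$, we have
$$R^*R=P_AP_BP_A-P_C,\qquad (R^*R)^m=(P_AP_BP_A)^m-P_C=0 .$$
A nilpotent self-adjoint operator is zero. Therefore $R=0$, and also $R^*=0$.
\end{proof}

\subsection{The classification}
Let $\A_0\subseteq\A$ be a set of representatives of the $G$-orbits. In the next statement we allow the zero representation.

\begin{theorem}\label{classification}
Let $M$ be a rich model of a supersimple theory of finite rank, and let $G=\aut(M)$.
\begin{enumerate}
\item Every representation $H$ of $G$ is the orthogonal sum of its new parts $H^A$, for $A\in\A$. Hence
$$H\cong\bigoplus_{A\in\A_0}I(A,H^A).$$
\item If $H\cong\bigoplus_{A\in\A_0}I(A,V(A))$, then $V(A)\cong H^A$ as representations of $\gal(A)$, for every $A\in\A_0$.
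\item Let $A,A'\in\A_0$. If $A\neq A'$, there is no non-zero bounded intertwiner $I(A,V)\to I(A',V')$. If $A=A'$, then restriction to $V$ is a bijection from the set of such intertwiners onto the set of bounded $\gal(A)$-intertwiners $V\to V'$.
\item The map $(A,V)\mapsto I(A,V)$ induces a bijection from the disjoint union of the unitary duals of the groups $\gal(A)$, for $A\in\A_0$, onto the unitary dual of $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $A\neq B$ belong to $\A$. By symmetry we may assume that $A\cap B\subsetneq A$. For $v\in H^A$, Theorem \ref{commute} gives
$$P_Bv=P_BP_Av=P_{A\cap B}\,v=0 .$$
So $H^A$ is orthogonal to $H^B$.

By definition, $H_A$ is the closed span of $H^A$ and the spaces $H_C$ with $C\subsetneq A$. By well-founded induction (Lemma \ref{lattice}), every $H_A$ is contained in the closed span of the new parts. By Lemma \ref{dense}, this span is $H$. Finally, $gH^A=H^{gA}$, so the sum of the new parts over the orbit of $A$ is $I(A,H^A)$.

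(2) Taking new parts commutes with orthogonal sums of representations, so this follows from Lemma \ref{induced}.

(3) Let $\Phi$ be a bounded intertwiner between two representations of $G$. Both $\Phi$ and $\Phi^*$ send $G_D$-invariant vectors to $G_D$-invariant vectors, so $\Phi P_D=P_D\Phi$ for every $D\in\A$. Therefore $\Phi$ maps the new part at $A$ into the new part at $A$.

In our situation, Lemma \ref{induced} shows that $\Phi(V)=0$ if $A\neq A'$, and that $\Phi(V)\subseteq V'$ if $A=A'$. The translates of $V$ span $I(A,V)$, so $\Phi$ is determined by $\Phi|_V$. Conversely, a bounded $\gal(A)$-intertwiner $\phi:V\to V'$ extends to $I(A,V)$ by the rule $gv\mapsto g\phi(v)$.

(4) By (3) and Schur's lemma, $I(A,V)$ is irreducible if and only if $V$ is. By (1), every irreducible representation of $G$ has this form. By (2), it determines $A\in\A_0$ and the equivalence class of $V$.
\end{proof}

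The assumption on the rank cannot be dropped, even for $\omega$-stable theories.

\begin{example}[Forests]\label{forest}
Let $M$ be the disjoint union of countably many copies of the countable tree in which every vertex has infinitely many neighbours. It is the countable saturated model of an $\omega$-stable theory of rank $\omega$, in which vertices from different components are independent. Let $a$ and $b$ be adjacent vertices, and put $A=\acl(a)$, $B=\acl(b)$ and $C=A\cap B$.

The zigzag follows a geodesic ray, so there are realizations of $\tp(a/C)$ arbitrarily far from $a$. By compactness, there is a realization $a'$ in another component of $\mathfrak{C}$. Hence $C\subseteq\acl(a)\cap\acl(a')=O$.

Let $H$ be the $\ell^2$-space of the set of components of $M$. The basis vector given by the component of $a$ lies in $H_A\cap H_B$, but not in $H_O$. So $P_AP_B\neq P_{A\cap B}$. By Lemma \ref{induced}, $H$ is not a sum of representations of the form $I(D,V)$.
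\end{example}

\subsection{Back to the complex field}
Choose algebraically independent $t_1,t_2,\ldots\in\CC$. Let $\Omega_n$ be the algebraic closure of $\QQ(t_1,\ldots,t_n)$ in $\CC$, and let $\Gamma_n:=\aut(\Omega_n)$ with the topology of pointwise convergence. These groups are locally compact, and $\Gamma_0$ is the absolute Galois group of $\QQ$.

\begin{cor}\label{complex}
Every representation of $\aut(\CC)$ is equivalent to $\bigoplus_{n\geqslant0}I(\Omega_n,V_n)$, where $V_n$ is a representation of $\Gamma_n$ which is unique up to equivalence. The irreducible representations of $\aut(\CC)$ are exactly the $I(\Omega_n,V)$ with $V$ irreducible. The analogous statement holds for every algebraically closed field of infinite transcendence degree.
\end{cor}

\begin{proof}
Combine Theorem \ref{classification}, Example \ref{fields} and Lemma \ref{loc.compact}.
\end{proof}

\begin{remark}
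One should not expect a more explicit list. The setwise stabilizer of $\QQ(t_1)$ is an open subgroup of $\Gamma_1$, and it has the discrete group $\mathrm{PGL}_2(\QQ)$ as a quotient. A countable group of type I is virtually abelian \cite{thoma}, and for second countable locally compact groups type I passes to open subgroups \cite{kallman}. Hence $\Gamma_1$ is not of type I. By Theorem \ref{classification}(3), the representations $V$ and $I(\Omega_1,V)$ have isomorphic commutants. So $\aut(\CC)$ is not of type I either, in contrast with the groups in \cite{tsankov}.
\end{remark}

We also obtain a statement in the style of de Finetti's theorem. Compare \cite{jahtsa} for the $\aleph_0$-categorical case.

\begin{cor}\label{finetti}
Let $(\xi_x)_{x\in\CC}$ be real random variables whose joint law $\mu$ is invariant under $\aut(\CC/\QQ^{\alg})$. Assume that the only invariant elements of $L^2(\mu)$ are the constants. If $K,L\subseteq\CC$ are algebraically closed subfields with $K\cap L=\QQ^{\alg}$, then the families $(\xi_x)_{x\in K}$ and $(\xi_x)_{x\in L}$ are independent.
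\end{cor}

\begin{proof}
We may assume that $K$ and $L$ have finite transcendence degree. Functions of finitely many coordinates have open stabilizers and are dense in $H:=L^2(\mu)$, so $H$ is a representation of $\aut(\CC/\QQ^{\alg})$. Square-integrable functions of the two families lie in $H_K$ and $H_L$ respectively. By Remark \ref{naming} and Theorem \ref{commute}, $P_KP_L$ is the projection onto the constants.
\end{proof}

The fields $K$ and $L$ need not be algebraically independent. For instance, they may be the algebraic closures of $\QQ(t_1,t_2)$ and $\QQ(t_3,t_2-t_1t_3)$, which are the fields of a generic point and of a generic line through it.

\section{Free groups and property (T)}

In this section we make \textbf{no assumption on the rank}. Let $F$ be the free group on $s$ and $t$. An \emph{action} of $F$ on a closed set always means an action by elementary permutations.

\subsection{Extending an action}

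\begin{lemma}\label{free.action}
Let $Z\subseteq X$ be small closed subsets of $\mathfrak{C}^{\eq}$, and let $F$ act on $Z$. There is a family $(X_f)_{f\in F}$ of closed sets containing $Z$, independent over $Z$ and with $X_1=X$, such that the action extends to $Z':=\acl(\bigcup_{f\in F}X_f)$ and satisfies $fX_h=X_{fh}$ for all $f,h\in F$.
\end{lemma}

\begin{proof}
Let $E:=\{s,s^{-1},t,t^{-1}\}$. The edges $\{f,ef\}$, for $f\in F$ and $e\in E$, make $F$ into a tree. We exhaust it by finite subtrees $S$, starting from $\{1\}$ and adding one vertex at a time. Let $\bar x_1$ enumerate $X$. We choose tuples $\bar x_f$ so that at each stage the following hold:
\begin{itemize}
\item the family $(\bar x_f)_{f\in S}$ is independent over $Z$;
\item for each $e\in E$, there is an elementary map $\theta^S_e$ which acts as $e$ on $Z$ and sends $\bar x_f$ to $\bar x_{ef}$ whenever $f,ef\in S$ (and is defined nowhere else).
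\end{itemize}
Note that $\theta^S_{e^{-1}}$ is the inverse of $\theta^S_e$. For $S=\{1\}$ both conditions are clear.

Suppose that we add the vertex $eh$, where $h\in S$, $e\in E$ and $eh\notin S$. Let $U$ be the domain of $\theta_e^S$. It is the union of $Z$ and some tuples $\bar x_f$ with $f\neq h$, so $\tp(\bar x_h/U)$ does not fork over $Z$. The image of this type under $\theta_e^S$ does not fork over $Z$ either. Let $\bar x_{eh}$ realize a non-forking extension of that image to $Z\cup\bigcup_{f\in S}\bar x_f$.

The enlarged family is independent over $Z$, and the enlarged maps for $e$ and $e^{-1}$ are elementary. The only new edge is $\{h,eh\}$, so the maps for the other two elements of $E$ do not change.

Let $X_f$ be the set enumerated by $\bar x_f$. The unions $\bigcup_S\theta^S_s$ and $\bigcup_S\theta^S_t$ are elementary permutations of $\bigcup_fX_f$. We extend them in any way to elementary permutations of $Z'$. Since $F$ is free, they define the required action.
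\end{proof}

\subsection{Kazhdan sets}
We use the following fact only for singular cardinals. It is needed because $|\CC|$ may be singular.

\begin{fact}[Harnik \cite{harnik}]\label{harnik}
In a countable superstable theory, the union of an elementary chain of $\lambda$-saturated models is $\lambda$-saturated.
\end{fact}

\begin{theorem}\label{kazhdan}
Let $T$ be countable and supersimple, and let $M$ be a rich saturated model of cardinality $\lambda$. Assume that $\lambda$ is regular or that $T$ is stable. Then there is a homomorphism $F\to G_O$ such that, for every representation $H$ of $G_O$, the group $F$ acts on $H\ominus H_O$ by a multiple of its regular representation. Moreover, for all $v\in H$,
\begin{equation}\label{gap}
\max\{\|sv-v\|,\|tv-v\|\}\;\geqslant\;\sqrt{2-\sqrt3}\;\|v-P_Ov\| .
\end{equation}
In particular, $\big(\{s,t\},\sqrt{2-\sqrt3}\,\big)$ is a Kazhdan pair for $G_O$.
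\end{theorem}

\begin{proof}
Let $\delta:=\lambda$ if $\lambda$ is regular, and $\delta:=\omega$ otherwise. We construct an increasing chain $(Z_\alpha)_{\alpha<\delta}$ of closed sets of cardinality at most $\lambda$, with compatible actions of $F$. We start from $Z_0:=O$ with the trivial action, and we take unions at limit stages.

Suppose that $Z_\alpha$ is given. Every model of $T$ of cardinality at most $\lambda$ embeds elementarily into $M$, so there is $M_\alpha\prec\mathfrak{C}$ with $M_\alpha\cong M$ and $Z_\alpha\subseteq M_\alpha^{\eq}$. Let $Z_{\alpha+1}$ be the set $Z'$ given by Lemma \ref{free.action} for $Z=Z_\alpha$ and $X=M_\alpha^{\eq}$.

The model $\bigcup_{\alpha<\delta}M_\alpha$ has cardinality $\lambda$. It is saturated, by regularity of $\lambda$ or by Fact \ref{harnik}. So it is isomorphic to $M$, and we may assume that it is equal to $M$. Then $M^{\eq}=\bigcup_{\alpha<\delta}Z_\alpha$, and we have a homomorphism $F\to G_O$.

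Let $H$ be a representation of $G_O$. By Remark \ref{naming}, the results of Section \ref{sec:galois} apply to it. If a member of $\A$ is contained in a directed union of closed sets, then it is contained in one of them. Together with Lemma \ref{dense}, this gives
\begin{equation}\label{layers}
H\ominus H_O=\bigoplus_{\alpha<\delta}\big(H_{Z_{\alpha+1}}\ominus H_{Z_\alpha}\big).
\end{equation}

Fix $\alpha<\delta$, and let $(X_f)_{f\in F}$ be the family used to define $Z_{\alpha+1}$. For a finite $S\subseteq F$, put $Y_S:=\acl(Z_\alpha\cup\bigcup_{f\in S}X_f)$. Independence of the family gives $Y_S\ind_{Y_{S\cap S'}}Y_{S'}$, so by Corollary \ref{orthogonal2}
$$P_{Y_{S'}}P_{Y_S}=P_{Y_{S\cap S'}} .$$
Let $W_S$ be the space of those vectors in $H_{Y_S}$ which are orthogonal to $H_{Y_{S'}}$ for all $S'\subsetneq S$. If $S\not\subseteq S'$, the displayed identity shows that $P_{Y_{S'}}$ vanishes on $W_S$. Hence the spaces $W_S$ are pairwise orthogonal. By induction on $|S|$, they span every $H_{Y_S}$. Since $W_\emptyset=H_{Z_\alpha}$ and $Z_{\alpha+1}=\bigcup_SY_S$, we obtain
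$$H_{Z_{\alpha+1}}\ominus H_{Z_\alpha}=\bigoplus_{S\neq\emptyset}W_S,\qquad fW_S=W_{fS}\quad\text{for }f\in F .$$
The group $F$ is torsion-free, so it acts freely on the set of its non-empty finite subsets. Therefore each summand in (\ref{layers}) is a multiple of the regular representation of $F$.

Finally, let $v\in H$ and $u:=v-P_Ov$. The elements $s$ and $t$ fix $P_Ov$, so by Fact \ref{kesten}
$$\|sv-v\|^2+\|tv-v\|^2=4\|u\|^2-\langle(s+s^{-1}+t+t^{-1})u,u\rangle\geqslant(4-2\sqrt3)\|u\|^2 .$$
This gives (\ref{gap}). If $v$ is a unit vector for which the left side of (\ref{gap}) is less than $\sqrt{2-\sqrt3}$, then $P_Ov$ is a non-zero invariant vector.
\end{proof}

\begin{cor}\label{propertyT}
The group $\aut(M)$ has property (T) in each of the following cases:
\begin{enumerate}
\item $M$ is an algebraically closed field of infinite transcendence degree, for example $M=\CC$;
\item $M$ is the countable saturated model of a countable $\omega$-stable theory.
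\end{enumerate}
\end{cor}

\begin{proof}
In both cases Theorem \ref{kazhdan} applies, by Examples \ref{saturated} and \ref{fields}. We first find a compact set $K\subseteq G$ with $KG_O=G$.

In case (1), let $k$ be the prime field and let $\mathcal{B}$ be a transcendence basis of $M$. The group $K:=\aut(M/k(\mathcal{B}))$ is profinite. It maps onto $\aut(k^{\alg})$ because $k(\mathcal{B})$ is a regular extension of $k$.

In case (2), the group $G$ is Polish, and $G/G_O$ is compact by Lemma \ref{loc.compact}. Under a continuous open surjection from a complete metric space onto a Hausdorff space, every compact set is the image of a compact set \cite[IX, \S2.10]{bourbaki}. This gives $K$.

We claim that $(K\cup\{s,t\},1/4)$ is a Kazhdan pair for $G$. Let $v$ be a unit vector which is moved by less than $1/4$ by every element of this set, and put $v_0:=P_Ov$. Since $\sqrt{2-\sqrt3}>1/2$, inequality (\ref{gap}) gives $\|v-v_0\|<1/2$, and so $\|v_0\|>1/2$.

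The projection $P_O$ commutes with $G$, hence $\|gv_0-v_0\|\leqslant 1/4$ for all $g\in K$. Since $G_O$ fixes $v_0$, the same holds for all $g\in G$. By Fact \ref{convex}, there is a $G$-invariant vector within distance $1/4$ of $v_0$, and this vector is non-zero.
\end{proof}

\section{Postlude}
In infinite rank, the first half of Problem \ref{problem} remains open. Example \ref{forest} shows that one has to induce also from stabilizers of classes of invariant equivalence relations which are not definable. The most natural test case is a group for which we already know property (T), by Corollary \ref{propertyT}.

\begin{question}
What are the unitary representations of the automorphism group of the countable saturated differentially closed field of characteristic zero?
\end{question}

Corollary \ref{finetti} does not extend to three subfields. If $\chi$ is a Haar random character of the discrete additive group $\CC/\QQ^{\alg}$, then $\chi(t_1)$, $\chi(t_2)$ and $\chi(t_1+t_2)$ are pairwise independent, but not jointly independent. This example uses individual elements of the subfields, which suggests our last question.

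\begin{question}
Consider a family of random variables indexed by the algebraically closed subfields of $\CC$ of transcendence degree one. If its law is invariant and ergodic under $\aut(\CC/\QQ^{\alg})$, must the variables be jointly independent?
\end{question}

\end{document}
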